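\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\abGal}[1]{\operatorname{Gal}(\overline{K}/#1)}

\begin{document}

\title{Bounds for Serre's open image theorem that do not involve the height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve without potential complex multiplication over a number field $K$, and let $N$ be the product of the primes at which $j(E)$ is not integral. We show that the $p$-adic Galois image of $E$ contains $\SL_2(\Z_p)$ for all but $O_K(\log\log(16N))$ primes $p$. We also bound the adelic index in terms of $\log N$ and the largest exceptional prime, polynomially in both when $K=\Q$. Neither the height of $E$ nor its primes of potentially good reduction appear in these bounds. The proof applies an estimate for many simultaneous linear forms in logarithms to values of modular units.
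\end{abstract}

\maketitle

{\small\noindent\textbf{Keywords}: Galois representations, elliptic curves, open image theorem, modular units, linear forms in logarithms}

\section{Introduction}\label{sec:Intro}

Let $K$ be a number field of degree $d$ and discriminant $\Delta_K$, and let $E/K$ be an elliptic curve with $\operatorname{End}_{\overline K}(E)=\Z$. We write $G_p\subseteq\GL_2(\Z_p)$ and $G_\infty\subseteq\GL_2(\widehat\Z)$ for the images of $\abGal{K}$ acting on the Tate modules of $E$. A prime $p$ is \emph{exceptional} if $G_p$ does not contain $\SL_2(\Z_p)$. Serre \cite{Serre72} proved that $G_\infty$ is open, and asked whether the exceptional primes are bounded in terms of $K$ alone.

Building on \cite{MW} and \cite{Zywina}, Lombardo \cite{Lombardo} bounded the index of $G_\infty$ by a polynomial in $d$ and the height of $E$. Our aim is to remove the height from such a bound. Let $N$ be the product of the rational primes at which $j=j(E)$ is not integral, let $\omega$ be their number, and set
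\[
T=\max\{4,\ |\Delta_K|,\ \log N\}.
\]
Thus $T$ only sees the primes of potentially multiplicative reduction, and sees them through a logarithm.

\begin{theorem}\label{thm:Main}
There are an absolute constant $\gamma$ and, for each number field $K$, a constant $C(K)$ such that the following hold for every elliptic curve $E/K$ without potential complex multiplication.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The curve $E$ has at most $C(K)\log T$ exceptional primes.
\item Let $P$ be the largest exceptional prime, or $P=1$ if there is none. Then
\[
[\GL_2(\widehat\Z):G_\infty]\le C(K)\cdot (PT)^{\gamma d}\cdot P^{\gamma\log(1+\omega)}.
\]
For $K=\Q$ the last factor can be omitted.
\end{enumerate}
\end{theorem}

The main work concerns normalizers of Cartan subgroups. In section \ref{sec:Cartan} we attach to $E$ an odd integer $\Lambda(E)$, its \emph{Cartan level}. It is divisible by every odd prime power $p^k$ such that the image of Galois modulo $p^k$ lies in the normalizer of a split or nonsplit Cartan subgroup.

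\begin{theorem}\label{thm:Cartan}
There is an effective absolute constant $\gamma$ with the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The part of $\Lambda(E)$ composed of primes less than $3T$ is at most $T^{\gamma d}$.
\item If a prime $p\ge 3T$ divides $\Lambda(E)$, then $\Lambda(E)\le p^{\gamma d}$.
\end{enumerate}
\end{theorem}

Applying (ii) to the smallest such $p$, and using over $\Q$ the results of Mazur and Serre recalled in section \ref{sec:Prelim}, we obtain:

\begin{corollary}\label{cor:Few}
Counted with multiplicity, $\Lambda(E)$ has at most $\gamma d$ prime factors $p\ge3T$. For $K=\Q$, the number of exceptional primes larger than $3\log N$ is bounded by an effective absolute constant.
\end{corollary}

\begin{remark}
Over $\Q$ the index is known to be $O_\varepsilon(\max\{1,h(j)\}^{2+\varepsilon})$, by Bisatt, Furio and Lombardo \cite{BFL}. In terms of the product $N_E$ of \emph{all} the bad primes, Zywina \cite{Zywina} and Furio \cite{Furio} give bounds of the shape $N_E^{O(\omega(N_E))}$. Bounds that are logarithmic in $N_E$ come from the Chebotarev theorem. They require the Riemann hypothesis, as in \cite{Serre81}, or a zero-free half-plane of the kind recently obtained in \cite{OpenAI}.

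All these estimates grow with the additive primes, which are the ones that can ramify in the quadratic field attached to a Cartan normalizer. None of them bounds the number of exceptional primes when $N$ is fixed. The exponential height bounds for $S$-integral points on modular curves in \cite{BS,Cai} do not do so either.
\end{remark}

\begin{remark}
We do not bound $P$, so we do not answer Serre's question. Turcas \cite{Turcas} has deduced a positive answer from the weak Bombieri--Lang conjecture. He reports \cite[\S1.4]{Turcas} that in December 2026 Alp\"oge announced Vojta's conjecture and an explicit positive answer to Serre's question, with the statements made public but not the proofs. Those statements would supersede theorem \ref{thm:Main}. We make no use of them, nor of any zero-free region. The constant $C(K)$ in part (ii) is ineffective, because we quote Arai's theorem for the small primes.
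\end{remark}

We now describe the strategy. If $n$ divides $\Lambda(E)$, then $E$ gives a point on a modular curve of level $n$. At some place this point is very close to a cusp, and there a modular unit takes a value very close to a cyclotomic number. Bilu's method \cite{Bilu} uses one such unit and one linear form in logarithms. The resulting bound is exponential in $n$ and polynomial in the residue characteristic of the place.

We use all the units at once. Their number $t$ is proportional to the degree of the field containing their values. With $t$ linear forms, the regulator of that field and the size of the residue field enter only through their $t$-th roots. The first is then polynomial in $n$, and the second is bounded once $t\ge\log N$. The denominator of $j$ remains to be dealt with. It is an $M$-th power with $M\ge\Lambda(E)^{1/2}$, and our estimate is exactly linear in the height of its $M$-th root. As in the classical treatment of perfect powers by Baker's method, this bounds $M$.

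Section \ref{sec:Prelim} collects the results we quote, and section \ref{sec:Logs} proves the estimate for linear forms. Section \ref{sec:Siegel} introduces the modular units and treats the primes at which $E$ has an isogeny. Theorem \ref{thm:Cartan} is proved in section \ref{sec:Cartan}. After some group theory in section \ref{sec:Groups}, we deduce theorem \ref{thm:Main} in section \ref{sec:Finale}.

\section{Preliminaries on Galois images and heights}\label{sec:Prelim}

\noindent\textbf{Notation.} The letter $c$ denotes effective absolute positive constants, not always the same. Absolute values extend the usual ones of $\Q$, and $h(\cdot)$ is the absolute logarithmic Weil height. We put $h=\max\{3,h(j)\}$. Minkowski's discriminant bound gives $d\le T$. Finally, $\mathcal B_p(k)$ is the kernel of $\SL_2(\Z_p)\to\SL_2(\Z/p^k\Z)$.

\smallskip

The stable Faltings height of $E$ is at most $h/12+c$, so \cite[Theorem 1.1]{Lombardo} gives
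\begin{equation}\label{eq:Lombardo}
[\GL_2(\widehat\Z):G_\infty]\le (dh)^c .
\end{equation}
We also need the following facts.

\begin{enumerate}[label=(G\arabic*),leftmargin=*]
\item There is $p_0(K)\ge5$ such that, for every exceptional prime $p>p_0(K)$, the image modulo $p$ lies in a Borel subgroup or in the normalizer of a Cartan subgroup. This combines Dickson's classification, \cite[IV-23, Lemma 3]{Serre68}, and Serre's exclusion of the projective images $A_4,S_4,A_5$ (see \cite[Introduction]{Mazur77} and \cite[\S8.4]{Serre81}).
\item For $K=\Q$ the Borel case does not occur for $p>37$ \cite{Mazur78}.
\item For each $p$ there is an integer $k$, depending only on $K$ and $p$, with $G_p\supseteq\mathcal B_p(k)$ \cite{Arai}.
\item If a finite set $\mathcal P$ contains $2,3,5$ and the exceptional primes, then $G_\infty$ contains $\prod_{p\notin\mathcal P}\SL_2(\Z_p)$ \cite[IV-26, Lemma 5]{Serre68}.
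\end{enumerate}

The next lemma is a weak form of results of Dobrowolski \cite{Dobrowolski} and Masser \cite{Masser}.

\begin{lemma}\label{lem:Relations}
Let $F$ be a number field of degree $D$. An element of $F^\times$ that is not a root of unity has height at least $(2D)^{-c}$. If $m$ elements of $F^\times$ of height at most $H\ge1$ are multiplicatively dependent, they satisfy a nontrivial relation with exponents bounded by $(2mDH)^{cm}$.
\end{lemma}

For a fractional ideal $\mathfrak a$ of a number field $L$ we set $h(\mathfrak a)=[L:\Q]^{-1}\sum_{\mathfrak P}|\ord_{\mathfrak P}\mathfrak a|\log \mathrm N\mathfrak P$.

\begin{lemma}\label{lem:Generators}
Let $L$ have degree $D$, and let $\mathfrak a_1,\dots,\mathfrak a_s$ be fractional ideals of $L$. Let $B_i\ge\max\{1,h(\mathfrak a_i)\}$. There are at most $s+D$ elements $\alpha_i\in L^\times$ such that
\[
\prod_i\max\{1,h(\alpha_i)\}\le \big((s+1)(2D)^c\big)^{s+D}\,|\Delta_L|^{1/2}(D+\log|\Delta_L|)^D\,B_1\cdots B_s,
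\]
and such that every $\xi\in L^\times$ with $(\xi)\in\langle\mathfrak a_1,\dots,\mathfrak a_s\rangle$ has a positive power in the group generated by the $\alpha_i$.
\end{lemma}

\begin{proof}
Consider the group of pairs $(x,\xi)\in\Z^s\times L^\times$ with $(\xi)=\prod\mathfrak a_i^{x_i}$. Send such a pair to the vector with coordinates $B_ix_i$ and $[L_v:\mathbb R]\,(\log|\xi|_v-D^{-1}\log|\mathrm N\xi|)$, where $v$ runs over all the archimedean places but one. The kernel consists of roots of unity. The vectors $x$ that occur form a subgroup of $\Z^s$ of index at most the class number $h_L$, and the pairs with $x=0$ give the unit lattice. Hence the image is a lattice of covolume at most $h_LR_L\prod B_i$. By \cite[Theorem 6.5]{Lenstra} we have $h_LR_L\le|\Delta_L|^{1/2}(D+\log|\Delta_L|)^D$.

If the image of $(x,\xi)$ has supremum norm $\mu$, then $h(\xi)\le(s+1)\mu$. If $\mu\ne0$, then $\mu\ge(2D)^{-c}$: this is clear for $x\neq0$, and for $x=0$ it follows from $h(\xi)\le\mu$ and lemma \ref{lem:Relations}. Now take for the $\alpha_i$ elements realizing the successive minima, and apply Minkowski's second theorem.
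\end{proof}

Finally we state a special case of Philippon's zero estimate (\cite{Philippon}; see \cite[Theorem 5.1]{Waldschmidt}).

\begin{lemma}\label{lem:Zero}
Let $\Sigma$ be a finite subset of $(\mathbb G_a^\rho\times\mathbb G_m)(\overline\Q)$ containing the identity, and let $R,S\ge1$. Suppose that a nonzero polynomial, of total degree at most $R$ in the first $\rho$ variables and of degree at most $S$ in the last, vanishes at all sums of $\rho+1$ elements of $\Sigma$. Then there is a proper subgroup of the form $W\times\{1\}$ or $W\times\mathbb G_m$, with $W$ a vector subspace, such that $\Sigma$ meets at most $2(\rho+1)R^{\rho-\dim W}S$ of its cosets.
\end{lemma}

\section{Simultaneous linear forms in logarithms}\label{sec:Logs}

That $t$ linear forms allow one to take the $t$-th root of the product of the heights is known from the work of Loxton \cite{Loxton}; see also \cite{Gaudron}. We need the same root to be taken of the remaining constant and of the size of the residue field. The proof uses Schneider's method with Laurent's interpolation determinants, along the lines of \cite[Chapter 7]{Waldschmidt}.

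\begin{theorem}\label{thm:Logs}
Let $F$ be a number field of degree $D$ and $w$ a place of $F$. Put $Q=1$ if $w$ is archimedean and $Q=\ell^{[F_w:\Q_\ell]}$ if $w\mid\ell$. Let $\alpha_1,\dots,\alpha_m,\beta_1,\dots,\beta_t\in F^\times$, with $t\ge1$. Suppose that the $\beta_k$ are multiplicatively independent and that each has a positive power in $\langle\alpha_1,\dots,\alpha_m\rangle$. Let $A_i\ge\max\{1,h(\alpha_i)\}$, and let $H\geq3$ be an upper bound for all the $A_i$ and $h(\beta_k)$. If $|\beta_k-1|_w\le e^{-U}$ for every $k$, then
\[
U\le\big(2mD\log(QH)\big)^{cm/t}\,\big(Q^3A_1\cdots A_m\big)^{1/t}.
\]
\end{theorem}

\begin{proof}
We may assume $U\ge1$. If $w\mid\ell$, we replace $\alpha_i$ by $\alpha_i^{\ord_w\ell}\ell^{-\ord_w\alpha_i}$, and multiply $A_i$ and $H$ by $2D$. As the $\beta_k$ are units at $w$, the hypotheses are preserved, and the $\alpha_i$ become units at $w$. Discarding some $\alpha_i$, we may also assume in all cases that they are multiplicatively independent. We still have $m\ge t$.

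Put $r=m$ if $w$ is finite and $r=m+1$ otherwise. Let $\Theta=\lceil 2mD\log(QH)\rceil\ge\max\{3,r,D\}$, let $a$ be a large absolute integer, and set
\[
Y=\big\lceil\Theta^{(2a+4)r/t}(Q^3A_1\cdots A_m)^{1/t}\big\rceil,\quad R=\Theta^aY,\quad S=\Theta^a,\quad J=\Theta^{2a-3}Y,\quad X=\Theta^3RS .
\]
Here and below $c$ is independent of $a$. Note that $\log Y\le ca\Theta^2$. It is enough to derive a contradiction from $U>\Theta^{2a}Y$.

\smallskip
\noindent\emph{Step 1: the linear forms.} If $w\mid\ell$, let $\lambda_i$ be the $\ell$-adic logarithm of $\alpha_i$, and let $\mathcal L\subseteq\Z^r$ be the group of those $s$ for which $\alpha^s=\prod\alpha_i^{s_i}$ is congruent to $1$ modulo $\ell^3$. Its index is at most $Q^3$. If $w$ is archimedean, let $\lambda_i$ be the principal logarithm, add an index $0$ with $\alpha_0=1$, $\lambda_0=2\pi i$, $A_0=1$, and let $\mathcal L=\Z^r$. In this case $|\lambda_i|\le7DA_i$. In both cases we put $\lambda(s)=\sum s_i\lambda_i$, so that $\alpha^s=\exp\lambda(s)$ for $s\in\mathcal L$.

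By lemma \ref{lem:Relations} there are nonzero integers $b_k$ and vectors $b^{(k)}\in\Z^r$, all bounded by $\exp(c\Theta^2)$, with $\lambda(b^{(k)})=b_k\log\beta_k$. The $b^{(k)}$ are linearly independent, because the $\beta_k$ are multiplicatively independent. Complete them to a basis of $\Q^r$ with $r-t$ standard basis vectors $e_i$. Cramer's rule gives an identity
\[
\delta s=\sum_k x_k(s)b^{(k)}+\sum_i z_i(s)e_i ,
\]
where $\delta\ne0$ and the coefficients of the linear forms $x_k,z_i$ are integers bounded by $\exp(c\Theta^3)$. Write $z=(z_i):\Z^r\to\Z^{r-t}$ and $\lambda^*(s)=\delta^{-1}\sum_i z_i(s)\lambda_i$.

Let $\mathcal L(y)=\{s\in\mathcal L:\ |s_i|\le y/A_i\text{ for all }i\}$. For $a$ large and $s\in\mathcal L(\Theta^3Y)$ we have
\begin{equation}\label{eq:Sizes}
h(\alpha^s)\le\Theta^4Y,\qquad |z_i(s)|\le Z:=\exp(ca\Theta^3),\qquad|\lambda(s)-\lambda^*(s)|_w\le e^{-U/2}.
\end{equation}
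Moreover $|\lambda(s)|_w$ and $|\lambda^*(s)|_w$ are at most $\ell^{-3}$ if $w\mid\ell$, and at most $2\Theta^7Y$ otherwise.

\smallskip
\noindent\emph{Step 2: a nonzero determinant.} The map $z$ is injective on $\mathcal L(Y)$. Indeed, if $s\in\mathcal L(2Y)$ and $z(s)=0$, then $|\lambda(s)|_w\le e^{-U/2}$. Liouville's inequality forces $\alpha^s=1$, hence $s_1=\dots=s_m=0$, and then $s_0=0$ in the archimedean case as well. By the pigeonhole principle,
\[
\#\mathcal L(Y)\ge Y^r/(Q^3A_1\cdots A_m)>X^{r-t}.
\]
We can therefore choose an affine subspace $V\subseteq\overline\Q^{\,r-t}$, of minimal dimension $\rho$, containing more than $X^\rho$ points of $z(\mathcal L(Y))$. Then $\rho\ge1$, and $V$ is spanned by these points. Fix $s^*\in\mathcal L(Y)$ with $z(s^*)\in V$, and put
\[
\Sigma=\{s-s^*:\ s\in\mathcal L(Y),\ z(s)\in V\}.
\]
Choose $\rho$ of the $z_i$ that form a system of coordinates on $V-z(s^*)$, and call them $y=(y_1,\dots,y_\rho)$. On the group generated by $\Sigma$, the function $\lambda^*$ is a linear form in $y$.

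Consider the points $(y(s),\alpha^s)$ for $s\in\Sigma$, and a subgroup as in lemma \ref{lem:Zero}. If $\dim W<\rho$, the minimality of $\rho$ shows that each coset contains at most $X^{\dim W}$ of these points, so they meet more than $X^{\rho-\dim W}$ cosets. If $\dim W=\rho$, each coset contains at most $2Y+1$ of them, so they meet more than $X/(3Y)$ cosets. In both cases this exceeds $2(\rho+1)R^{\rho-\dim W}S$.

It follows that the $n_0=\binom{R+\rho}{\rho}S$ functions
\[
s\longmapsto y(s)^\kappa\alpha^{ls}\qquad(\kappa\in\Z_{\ge0}^\rho,\ |\kappa|\le R,\ 0\le l<S)
\]
are linearly independent on the set of sums of $\rho+1$ elements of $\Sigma$. This set lies in $\mathcal L(\Theta^3Y)$. Let $\mathcal D$ be a nonzero $n_0\times n_0$ minor of the matrix of values. From \eqref{eq:Sizes} we get $h(\mathcal D)\le n_0(\log n_0+R\log Z+\Theta^4SY)$, whence
\begin{equation}\label{eq:Lower}
\log|\mathcal D|_w\ge-Dh(\mathcal D)\ge-n_0\,ca\,\Theta^{a+5}Y .
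\end{equation}

\smallskip
\noindent\emph{Step 3: the upper bound.} Write the entries of $\mathcal D$ as
\[
y(s)^\kappa\alpha^{ls}=y(s)^\kappa\sum_{i<J}\frac{(l\lambda^*(s))^i}{i!}+\varepsilon_{\kappa,l}(s).
\]
We have $|l\lambda^*(s)|_w\le2\Theta^{a+7}Y\le J/10$ in the archimedean case and $|(l\lambda^*(s))^i/i!|_w\le \ell^{-2i}$ otherwise. Together with \eqref{eq:Sizes}, this gives $|\varepsilon_{\kappa,l}(s)|_w\le2Z^Re^{-J}$. The main terms are bounded by $Z^R\exp(2\Theta^{a+7}Y)$.

The main terms lie in the span of the polynomials $y^\kappa(\lambda^*)^i$ with $|\kappa|\le R$ and $i<J$. After a linear change of variables, $\lambda^*$ is a multiple of the first coordinate. The dimension of this span is therefore at most
\[
(R+J)\binom{R+\rho-1}{\rho-1}\le\frac{2J\Theta}{R}\binom{R+\rho}{\rho}\le\frac{n_0}{2}.
\]
Expand $\mathcal D$ by multilinearity in the rows. Every term with more than $n_0/2$ rows of main terms vanishes, so
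\[
|\mathcal D|_w\le 2^{n_0}\,n_0!\,\big(2Z^R\exp(2\Theta^{a+7}Y)\big)^{n_0}e^{-Jn_0/2}.
\]
Comparing with \eqref{eq:Lower} we find $J\le ca\Theta^{a+7}Y$, that is, $\Theta^{a-10}\le ca$. This is false for large $a$.
\end{proof}

\section{Siegel functions and cusps}\label{sec:Siegel}

Fix an odd integer $n\ge3$. For a nonzero $x\in E[n]$, let $g(x)\in\overline K^\times$ be the value at $E$ of the $12n$-th power of the corresponding Siegel function. We recall its properties from \cite[Chapter 2, \S\S1--2]{KL}. We have $g(-x)=g(x)$, and $\sigma g(x)=g(\sigma x)$ for $\sigma\in\abGal{K}$. Both $g(x)$ and $n^{12n}/g(x)$ are integral over $\Z[j]$.

Call a place \emph{cuspidal} if it is archimedean or satisfies $|j|>1$. At a cuspidal place of $\overline K$ we choose a uniformization of $E$ by $\mathbb G_m/q^{\Z}$. In the finite case $|q|=|j|^{-1}$, and the uniformization is Galois-equivariant up to sign. In the archimedean case we take $|q|\le e^{-\pi\sqrt3}$, so that $\log|q|^{-1}=\log^+|j|+O(1)$. Let $q_n$ be an $n$-th root of $q$ and $\zeta$ a primitive $n$-th root of unity. If $x$ corresponds to $z=q_n^a\zeta^{a'}$ with $0\le a<n$, then
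\begin{equation}\label{eq:Product}
g(x)=\zeta^{6aa'}q_n^{6a^2-6an+n^2}\Big((1-z)\prod_{k\ge1}(1-q^kz)(1-q^k/z)\Big)^{12n}.
\end{equation}

By a \emph{primitive form} we mean a surjective homomorphism $E[n]\to\Z/n\Z$. Up to sign, the primitive forms index the cusps of $X(n)$. Each cuspidal place gives one, namely $b:x\mapsto a$. Let $B(y)=\{y\}^2-\{y\}+1/6$. For a real function $m$ on $E[n]\smallsetminus\{0\}$ put
\[
\|m\|=\sum_x|m(x)|,\qquad e_m(b)=6n^2\sum_x m(x)B(b(x)/n).
\]
Then $|e_m(b)|\le n^2\|m\|$. If $m$ is integer-valued, $e_m$ is the divisor of a modular unit of level $n$, whose value at $E$ is $g^m=\prod g(x)^{m(x)}$. In particular $\sum_b e_m(b)=0$ for all $m$. From \eqref{eq:Product} and the integrality properties we get, at every place,
\begin{equation}\label{eq:Local}
\Big|\sum_x m(x)\log|g(x)|-\frac{e_m(b)}{n}\log|q|\Big|\le
\begin{cases}
c\,n\,\|m\|\log n&\text{(archimedean)},\\
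12\,n\,\|m\|\log|n|^{-1}&\text{(finite)},
\end{cases}
\end{equation}
where the term in $q$ is omitted if the place is not cuspidal.

The following is a quantitative form of the Kubert--Lang description of the divisors of Siegel units.

\begin{lemma}\label{lem:Divisors}
Let $G\subseteq\operatorname{Aut}E[n]$ be a subgroup containing $-1$. Let $f$ be a $G$-invariant real function on the primitive forms whose values sum to zero. Then $f=e_m$ for some $G$-invariant $m$ with $\|m\|\le3\max|f|$.
\end{lemma}

\begin{proof}
Extend $f$ by zero to $\operatorname{Hom}(E[n],\Z/n\Z)$. Being even, it is a combination of the $n^2$ functions $b\mapsto\cos(2\pi b(x)/n)$, with coefficients bounded by $\max|f|$. M\"obius inversion in the Fourier series of $B$ gives
\[
\cos(2\pi y)=\pi^2\sum_{k\ge1}\mu(k)k^{-2}B(ky).
\]
Hence $f(b)=6n^2\sum_{x\in E[n]}m(x)B(b(x)/n)$ with $\sum|m(x)|\le(\pi^4/36)\max|f|$. Averaging over $G$ makes $m$ invariant. Summing over the primitive forms then shows that $m(0)=0$.
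\end{proof}

For each cuspidal place $v$ of $K$ we fix an extension to $\overline K$, and write $q_v$ and $b_v$ for the associated parameter and primitive form. The next lemma is a version of Runge's method, as applied to modular curves by Bilu and Parent \cite{BP}.

\begin{lemma}\label{lem:Runge}
Let $\mathcal X$ be a nonempty set of primitive forms, stable under $-1$ and under Galois. If $h>n^c$, there is a cuspidal place $v$ of $K$ with $b_v\in\mathcal X$ and
\[
\log|q_v|_v^{-1}\ge\frac{h}{2n^2(1+\omega)}.
\]
\end{lemma}

\begin{proof}
Let $\theta\ge n^{-2}$ be the proportion of primitive forms lying in $\mathcal X$. By lemma \ref{lem:Divisors} we can write $\mathbf 1_{\mathcal X}-\theta=e_m$, with $m$ Galois-invariant and $\|m\|\le3$. The product of the $g(x)$ over a Galois orbit lies in $K^\times$. Writing $d_v$ for the local degrees, the product formula and \eqref{eq:Local} therefore give
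\[
\sum_{b_v\in\mathcal X}\frac{d_v}{d}\log|q_v|_v^{-1}=\theta\sum_{v\text{ cuspidal}}\frac{d_v}{d}\log|q_v|_v^{-1}+O(n^3)=\theta h+O(n^3).
\]
The cuspidal places lie above $1+\omega$ places of $\Q$, so their weights $d_v/d$ sum to at most $1+\omega$. The lemma follows.
\end{proof}

\begin{corollary}\label{cor:Borel}
There are at most $c\log(2d(1+\omega))$ primes $p$ for which $E$ has a $K$-rational isogeny of degree $p$.
\end{corollary}

\begin{proof}
Let $s$ be the least integer with $2^s>d(1+\omega)$. Suppose that there are at least $s$ such odd primes, and let $n$ be the product of the $s$ smallest. For each $p\mid n$ choose a stable line in $E[p]$. Sorting the primitive forms according to which of these lines they kill, we obtain $2^s$ disjoint sets as in lemma \ref{lem:Runge}. Since $K$ has fewer than $2^s$ cuspidal places, we must have $h\le n^c$.

The product of all the primes in question is at most the adelic index, which is at most $n^c$ by \eqref{eq:Lombardo}, because $n>d$. Those that are odd and do not divide $n$ exceed $n^{1/s}$, so there are at most $cs$ of them.
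\end{proof}

\section{Bounding the Cartan level}\label{sec:Cartan}

\subsection{Cartan structures}

\begin{definition}
Let $n$ be odd. A \textbf{Cartan structure of level $n$} on $E$ is an element $\phi\in\operatorname{End}E[n]$ of trace zero, nonzero modulo each prime factor of $n$, such that for every $\sigma\in\abGal{K}$ we have
\[
\sigma\phi\sigma^{-1}=\epsilon(\sigma)\phi\qquad\text{with }\epsilon(\sigma)\in\Z/n\Z,\quad\epsilon(\sigma)^2=1.
\]
For $n=p^k$ it is \textbf{regular} if $\det\phi\not\equiv0\pmod{p^{\min\{k,2\}}}$. The \textbf{Cartan level} $\Lambda=\Lambda(E)$ is the product, over all odd primes $p$, of the largest power of $p$ at which $E$ has a regular Cartan structure.
\end{definition}

An invertible $\phi$ corresponds to the normalizer of a split or nonsplit Cartan subgroup; the definition also allows ramified ones. A Cartan structure of level $p^k$ confines the image of Galois to a group of order at most $2\,\#(\Z/p^k\Z)[\phi]^\times\le2p^{2k-2}(p^2-1)$. Such a group has index at least $p^k$ in $\GL_2(\Z/p^k\Z)$. Thus $\Lambda$ is finite, and \eqref{eq:Lombardo} gives
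\begin{equation}\label{eq:LambdaHeight}
\Lambda\le(dh)^c.
\end{equation}
The prime factors of $\Lambda$ are exceptional, and $E$ has a Cartan structure of level $n$ for every $n\mid\Lambda$.

The next lemma extends an observation of Serre on Tate curves.

\begin{lemma}\label{lem:Poles}
There is an integer $M\ge\Lambda^{1/2}$ that divides $\ord_v j$ for every finite cuspidal place $v$ of $K$.
\end{lemma}

\begin{proof}
Let $n=p^k$ exactly divide $\Lambda$, and let $\phi$ be a regular structure of level $n$. Let $\delta\in\{0,1\}$ be the valuation of $\det\phi$; note that $\delta=0$ if $k=1$. In the basis $(\zeta,q_n)$, a Galois automorphism over $K_v(\zeta)$ acts, up to sign, by a matrix $\left(\begin{smallmatrix}1&\kappa\\0&1\end{smallmatrix}\right)$. This matrix has odd order, so it commutes with $\phi$. Hence $\kappa$ kills the first column of $\phi$. It follows that $\kappa\det\phi=0$, that is, $p^\delta\kappa=0$.

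Consequently $q^{p^\delta}$ is an $n$-th power in $K_v(\zeta)$. As $p$ is odd, $H^1(K_v(\zeta)/K_v,\mu_n)=0$, so it is already an $n$-th power in $K_v$. Thus $p^{k-\delta}$ divides $\ord_vq=-\ord_vj$, and $k-\delta\ge k/2$.
\end{proof}

\subsection{The main estimate}
Let $\chi$ be the cyclotomic character of $\abGal{K}$ modulo $n$.

\begin{proposition}\label{prop:Main}
Suppose that $E$ has a Cartan structure of level $n$, and that the image of $\chi^2$ has order $\nu\ge T$. Let $M\ge1$ divide $\ord_vj$ for every finite cuspidal place $v$ of $K$. Then
\[
h\le n^{cd}\max\{1,h/M\}.
\]
\end{proposition}

\begin{proof}
The numbers $d$, $|\Delta_K|$ and $\log N$ are all at most $T\le\nu\le n$. We may assume that $h$ exceeds any fixed power of $n$. Let $L$ be the fixed field of $\ker\chi^2$ and let $F=K(\mu_n)$. Then $L\subseteq F$, the degree of $L$ over $\Q$ is $d\nu$, and its root discriminant is at most $n|\Delta_K|\le n^2$. Let $G\subseteq\operatorname{Aut}E[n]$ be generated by $-1$ and the image of $\abGal{L}$. Put $t=\nu-2\ge\nu/2$.

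\smallskip
\noindent\emph{Step 1: choice of a place.} Let $\phi$ be the Cartan structure. Fixing a basis of $E[n]$, put $\psi(b)=\det(b,b\circ\phi)\in\Z/n\Z$. Since $\chi$ is the determinant of the action on $E[n]$, we have
\begin{equation}\label{eq:Psi}
\psi(b\circ\sigma)=\epsilon(\sigma)\chi(\sigma)\psi(b).
\end{equation}
Let $\mathcal X$ be the set of $b$ for which $\psi(b)$ is a unit. It is stable under $-1$ and Galois, and it is nonempty because $\phi$ is not scalar modulo any prime factor of $n$. By lemma \ref{lem:Runge} there is a cuspidal place $v$ with $b_v\in\mathcal X$ such that
\begin{equation}\label{eq:Close}
\tau:=\log|q_n|^{-1}\ge h/(5n^4).
\end{equation}
Let $w$ be the place of $F$ induced by the chosen extension of $v$, and define $Q$ as in theorem \ref{thm:Logs}.

Suppose that $w\mid\ell$. Every $\sigma$ in the decomposition group satisfies $b_v\circ\sigma=\pm b_v$, so \eqref{eq:Psi} gives $\chi(\sigma)^2=1$. Hence $\operatorname{Gal}(F_w/K_v)$ is killed by $2$. It embeds in $\operatorname{Gal}(\Q_\ell(\mu_n)/\Q_\ell)$, a product of two cyclic groups, so it has order at most $4$. In all cases, therefore,
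\begin{equation}\label{eq:Q}
Q\le N^{4d},\qquad Q^{3/t}\le e^{24d}.
\end{equation}

\smallskip
\noindent\emph{Step 2: the units.} By \eqref{eq:Psi}, the function $\psi^2$ is $G$-invariant and takes at least $\nu$ values on $\mathcal X$. So $G$ has at least $\nu$ orbits on the primitive forms. By lemma \ref{lem:Divisors} there are characteristic functions $o_0,\dots,o_t$ of $G$-orbits in $E[n]\smallsetminus\{0\}$ with $e_{o_0},\dots,e_{o_t}$ linearly independent.

If all the $e_{o_k}(b_v)$ vanish, put $m_k=o_k$. Otherwise assume $e_{o_0}(b_v)\neq0$ and put $m_k=e_{o_0}(b_v)o_k-e_{o_k}(b_v)o_0$. In either case the functions $e_{m_1},\dots,e_{m_t}$ are linearly independent and vanish at $b_v$, and $\|m_k\|\le n^6$.

Set $u_k=g^{m_k}\in L^\times$. By \eqref{eq:Product} we can write $u_k=\eta_k\beta_k$, where $\eta_k\in\Q(\mu_n)^\times$ is the constant term of the expansion of $u_k$ at $w$, and $\beta_k\in F^\times$ is the value of a series in $1+q_n\Z[\zeta][[q_n]]$. We have $h(\eta_k)\le n^c$, and \eqref{eq:Local} gives $h(\beta_k)\le n^ch$.

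For $y\in\Z^t$ let $m=\sum y_km_k$ and $\beta^y=\prod\beta_k^{y_k}$. Taking logarithms in \eqref{eq:Product}, we get
\begin{equation}\label{eq:LogSeries}
\log\beta^y=\sum_{i\ge1}\frac{a_i}{i}q_n^i ,
\end{equation}
where $a_i\in\Z[\zeta]$ has all its conjugates bounded by $24n\|m\|i^2$. In particular
\begin{equation}\label{eq:Small}
|\beta_k-1|_w\le e^{-\tau/2}\qquad(1\le k\le t).
\end{equation}

\smallskip
\noindent\emph{Step 3: the $\beta_k$ are multiplicatively independent.} Otherwise lemma \ref{lem:Relations} gives $y\neq0$ with $\beta^y=1$ and $\log\|m\|\le cn\log h$. Since $e_m\ne0$, the modular unit attached to $m$ is not constant. Its logarithmic derivative is a nonzero holomorphic modular form of weight $2$ for $\Gamma(n)$, with expansion $\sum a_iq_n^i$. By the valence formula, the first nonzero coefficient $a_{i_0}$ has $i_0\le n^3$.

Taking the norm gives $|a_{i_0}|_w\ge(24n^7\|m\|)^{-n}$. By \eqref{eq:Close}, $\tau$ exceeds any fixed multiple of $n^2\log h$. Thus the term of index $i_0$ in \eqref{eq:LogSeries} is larger than the sum of the others, and the series has a nonzero value of absolute value less than $1$. This contradicts $\beta^y=1$.

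\smallskip
\noindent\emph{Step 4: application of theorem \ref{thm:Logs}.} Suppose that the ideals $(u_k^n)$ lie in a group generated by $s\le n^c$ fractional ideals of $L$, of heights at most $B_1,\dots,B_s$, where $1\le B_i\le n^ch$. We claim that
\begin{equation}\label{eq:General}
h\le(n\log h)^{c(d+s/\nu)}(B_1\cdots B_s)^{1/t}.
\end{equation}
Take as the $\alpha_i$ the elements provided by lemma \ref{lem:Generators}, together with $\eta_1,\dots,\eta_t$, and put $A_i=\max\{1,h(\alpha_i)\}$. There are at most $s+(d+1)\nu$ of them, each $\beta_k$ has a positive power in the group they generate, and
\[
\prod A_i\le n^{c(s+d\nu)}B_1\cdots B_s .
\]
We can thus apply theorem \ref{thm:Logs} with $U=\tau/2$ and $\log(QH)\le n^c\log h$. The claim follows from \eqref{eq:Close}, \eqref{eq:Q} and \eqref{eq:Small}.

\smallskip
\noindent\emph{Step 5: conclusion.} We use \eqref{eq:General} twice. By \eqref{eq:Local}, the $u_k$ are units outside $nN$. Taking as generators the primes of $L$ that divide $nN$, we have $s\le3nd\nu$ and may take $B_i=n$. This gives $\log h\le cn^2\log(n\log h)$, and hence
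\begin{equation}\label{eq:Crude}
\log h\le n^c.
\end{equation}

Next define a fractional ideal $\mathfrak a_k$ of $L$, supported at the cuspidal primes, by
\[
\ord_{\mathfrak P}\mathfrak a_k=e_{m_k}(b_{\mathfrak P})\,\frac{\ord_{\mathfrak P}(1/j)}{M},
\]
where $b_{\mathfrak P}$ is the primitive form attached to a place above $\mathfrak P$. Write $(u_k^n)=\mathfrak a_k^M\mathfrak c_k$. Then $h(\mathfrak a_k)\le n^8h/M$, while \eqref{eq:Local} gives $h(\mathfrak c_k)\le12n^8\log n$. Apply \eqref{eq:General} to the $2t$ ideals $\mathfrak a_k,\mathfrak c_k$. Exactly $t$ of the bounds $B_i$ involve $h/M$, so
\[
h\le(n\log h)^{cd}\max\{1,h/M\}.
\]
Together with \eqref{eq:Crude}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:Cartan}]
Let $n$ be a divisor of $\Lambda$ for which $\nu\ge T$, and take $M$ as in lemma \ref{lem:Poles}. By proposition \ref{prop:Main}, either $M\le n^{cd}$ or $h\le n^{cd}$. Using $\Lambda\le M^2$ in the first case and \eqref{eq:LambdaHeight} in the second, we obtain
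\begin{equation}\label{eq:Divisor}
\Lambda\le n^{cd}.
\end{equation}

A prime $p\ge3T$ is unramified in $K$, so for $n=p$ we have $\nu=(p-1)/2\ge T$. This proves (ii).

For any odd $n$, the group $(\Z/n\Z)^\times$ has at least $\sqrt n/2$ squares, so $\nu\ge\sqrt n/(2d)$. Thus $\nu\ge T$ as soon as $n\ge4T^4$. If the integer considered in (i) is at least $4T^4$, it has a divisor $n$ between $4T^4$ and $12T^5$, and \eqref{eq:Divisor} gives $\Lambda\le T^{cd}$. This proves (i).
\end{proof}

\section{Group theory for $\GL_2(\Z_p)$}\label{sec:Groups}

We now show that, up to isogeny, Cartan structures account for the whole of the $p$-adic index.

\begin{proposition}\label{prop:Groups}
Let $p\ge5$, and let $G\subseteq\GL_2(\Z_p)$ be an open subgroup whose reduction modulo $p$ lies in a Borel subgroup or in the normalizer of a Cartan subgroup. There exist a $G$-stable lattice $W\subset\Q_p^2$, an integer $k\ge0$ and an element $\phi\in\operatorname{End}W$ of trace zero such that:
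\begin{enumerate}[leftmargin=*]
\item $v_p(\det\phi)\le1$;
\item $g\phi g^{-1}\equiv\pm\phi\pmod{p^k}$ for every $g\in G$;
\item in a basis of $W$, the group $G$ contains $\mathcal B_p(8k+8)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the Schur--Zassenhaus theorem, $G=G_1\rtimes H$, where $G_1$ is a pro-$p$ group and $H$ is finite of order prime to $p$. The projective image of $H$ is cyclic or dihedral. Let $\mathfrak l$ be the special Lie algebra of $G_1$ in the sense of \cite{Lombardo}, that is, the $\Z_p$-span of the elements $g-\frac12\operatorname{tr}(g)\operatorname{Id}$ with $g\in G_1$. It has rank $3$ and is stable under conjugation by $H$, and $G_1\subseteq\Z_p\operatorname{Id}+\mathfrak l$.

Since $p\nmid\#H$, the quadratic lattice $(\mathfrak l,\det)$ has an $H$-stable Jordan splitting. Refine it to an orthogonal basis $\phi_1,\phi_2,\phi_3$, and put $v_i=v_p(\det\phi_i)\ge0$. The $\phi_i$ anticommute, and $[\phi_1,\phi_2]=2\phi_1\phi_2$ lies in $\mathfrak l\cap\Q_p\phi_3=\Z_p\phi_3$. Hence $v_3\le v_1+v_2$, and likewise for the other orderings. We number the basis so that either $v_1<v_2<v_3$ or $v_2=v_3$. With $k=\lfloor v_2/2\rfloor$ we then have
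\[
v_2,v_3\ge2k,\qquad\max v_i\le2v_2\le4k+2 .
\]

Put $\psi_i=p^{-\lfloor v_i/2\rfloor}\phi_i$ and $\mathfrak m=\bigoplus\Z_p\psi_i$. The $\psi_i$ anticommute and have squares in $\Z_p$, so they generate an order. This order is normalized by the finite group $H$, so some lattice $W$ is stable under both. It is then stable under $G$. The lattice $\mathfrak m$ is contained in the unimodular lattice $\mathfrak{sl}(W)$, and its dual is contained in $p^{-1}\mathfrak m$. Therefore
\[
\mathfrak l\supseteq p^{2k+1}\mathfrak m\supseteq p^{2k+2}\mathfrak{sl}(W).
\]
By \cite[Theorem 4.2 (i)]{Lombardo}, a closed pro-$p$ subgroup of $\GL_2(\Z_p)$ whose special Lie algebra contains $p^s\mathfrak{sl}_2(\Z_p)$, with $s\ge1$, contains $\mathcal B_p(4s)$. This gives (3).

Suppose first that the $v_i$ are not all equal. Then $\Z_p\phi_1$ is a Jordan component, so $H$ preserves $\psi_1$ up to sign. Modulo $p^k\operatorname{End}W$, the group $G_1$ lies in $\Z_p+\Z_p\psi_1$. Thus $\phi=\psi_1$ satisfies (1) and (2).

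If the $v_i$ are all equal, then $G_1$ is scalar modulo $p^k$. The image of $H$ in $\GL(W/pW)$ lies in the normalizer of a Cartan subgroup, so it preserves an invertible element of trace zero up to sign. As $p\nmid\#H$, this element lifts to a $\phi\in\mathfrak{sl}(W)$ with the same properties.
\end{proof}

\section{The adelic index}\label{sec:Finale}

\begin{proof}[Proof of theorem \ref{thm:Main} (i)]
By (G1), an exceptional prime $p>p_0(K)$ is either the degree of a $K$-rational isogeny or a divisor of $\Lambda(E)$. Corollary \ref{cor:Borel} allows at most $c\log(2d(1+\omega))\le c\log T$ primes of the first kind. Theorem \ref{thm:Cartan} allows at most $cd\log T$ primes of the second kind.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:Main} (ii)]
Let $\mathcal P$ consist of the exceptional primes and the primes $p\le p_0(K)$. For each $p\in\mathcal P$ with $p>p_0(K)$, apply proposition \ref{prop:Groups} to $G_p$. Up to scaling, the resulting lattices are the Tate modules of a curve $K$-isogenous to $E$. An isogeny does not change $N$ or the set of exceptional primes. Nor does it change the adelic index, because Haar measure is invariant under conjugation. We may therefore replace $E$ by this curve.

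When the integer $k$ of proposition \ref{prop:Groups} is at least $2$, the element $\phi$ gives a regular Cartan structure of level $p^k$. Thus $k\le v_p(\Lambda)+1$ in all cases. Using (G3) for the small primes, we obtain for each $p\in\mathcal P$ an integer $k_p\ge2$ with $G_p\supseteq\mathcal B_p(k_p)$, such that $k_p$ is bounded in terms of $K$ for $p\le p_0(K)$, and $k_p=8v_p(\Lambda)+16$ otherwise. Let $I$ be the product of the primes that are degrees of $K$-rational isogenies of $E$. By (G1),
\begin{equation}\label{eq:Level}
\prod_{p\in\mathcal P}p^{k_p}\le C(K)(I\Lambda)^{24}.
\end{equation}

We assemble the local images as in \cite[\S9]{Lombardo}, following Serre. Let $H$ be the kernel of $G_\infty\to\prod_{p\in\mathcal P}\GL_2(\mathbb F_p)$. Its index $e$ is at most $\prod_{p\in\mathcal P}p^4$. For $p\in\mathcal P$ the projection $H_p$ of $H$ is a pro-$p$ group, so the projection of $H$ to $\prod_{p\in\mathcal P}\GL_2(\Z_p)$ is $\prod H_p$. Moreover $H_p$ contains the $e$-th power of every element of $G_p$, and hence contains $\mathcal B_p(k_p+v_p(e))$.

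The derived subgroup of $\mathcal B_p(k)$ contains $\mathcal B_p(2k+2v_p(2))$ by \cite[Lemma 3.3]{Lombardo}. Passing to the closed derived subgroup of $H$ and using (G4), we find
\[
G_\infty\supseteq\prod_{p\in\mathcal P}\mathcal B_p\big(2k_p+2v_p(2e)\big)\times\prod_{p\notin\mathcal P}\SL_2(\Z_p).
\]
Since $\det G_\infty$ has index at most $d$ in $\widehat\Z^\times$, it follows from \eqref{eq:Level} that
\[
[\GL_2(\widehat\Z):G_\infty]\le d\,(2e)^6\prod_{p\in\mathcal P}p^{6k_p}\le C(K)(I\Lambda)^c .
\]
Theorem \ref{thm:Cartan} gives $\Lambda\le\max\{P,T\}^{cd}$, and corollary \ref{cor:Borel} gives $I\le P^{c\log(2d(1+\omega))}$. This is the required bound. For $K=\Q$, the integer $I$ is bounded by (G2).
\end{proof}

\begin{remark}
Suppose that $j$ is an algebraic integer. Then $N=1$, and theorem \ref{thm:Main} says that the number of exceptional primes is bounded in terms of $K$ and that the index is at most $C(K)P^{\gamma d}$. Even in this case our method gives no bound on a single prime. Proposition \ref{prop:Main} is used at a divisor $n$ of $\Lambda$ to bound the rest of $\Lambda$, and \eqref{eq:Divisor} is empty when $n=\Lambda$.
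\end{remark}

\end{document}
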